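\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bM}{\overline{\mathbf{M}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Ram}{\mathrm{Ram}}
\newcommand{\Exc}{\mathrm{Exc}}

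\begin{document}

\title[Sections of fibred surfaces]{A linear bound for the number of sections of a fibred surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-constant curve of genus $g\geq 5$ over a complex function field of genus $q$ has at most $c(q)\,g$ rational points. The bound involves neither the Mordell--Weil rank nor the places of bad reduction, and its order of growth in $g$ is optimal. It follows from a height inequality of Vojta's type with no additive constant, valid for all but $O(g)$ algebraic points. The proof applies Simpson's inequality to a high symmetric power of the Higgs bundle $\cO\oplus\Omega$, modified along the conormal line of a curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Description of the problem}

We work over $\CC$. The genus of an irreducible curve is that of its normalization.

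\begin{definition}
A {\bf fibred surface of genus $g$} is a morphism $f:X\to B$ from a smooth projective surface onto a smooth projective curve, with connected fibres of genus $g$ and no $(-1)$-curve in a fibre. It is {\bf constant} if it is the projection of a product onto $B$. We write $q$ for the genus of $B$, $X_\eta$ for the generic fibre, and $\omega=K_X-f^*K_B$.
\end{definition}

For $g\geq 2$, fibred surfaces correspond to smooth curves over $\CC(B)$, and sections correspond to rational points.

Abramovich and Vistoli \cite{A-V} compactified the moduli of fibred surfaces with $\nu$ sections by regarding them as maps $B\to\bM_{g,\nu}$. Starting from their construction, La Nave \cite{LN} found the stable limits of elliptic surfaces with a section; see \cite{A-B}, \cite{I-Z} for later developments. These works describe the boundary. There is a more basic question about the interior: {\it for which $\nu$ does a non-constant fibred surface of genus $g$ with $\nu$ sections exist?}

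In genus $1$ there is no restriction, since the sections form a group which may be infinite. In genus $g\geq2$ each non-constant surface has finitely many sections, by Manin and Grauert. The {\bf uniformity problem} of Caporaso, Harris and Mazur \cite{CHM}, in its function field form, asks for a bound in terms of $g$ and $q$ alone, and then for the size of the best bound. The curves $y^2=\prod_{i=1}^{2g+2}(x-a_i)$, with $a_i\in\CC(B)$, show that it is at least $2g+2$. We will prove that linear growth in $g$ is the truth.

\subsection{Previous work}

Caporaso \cite{C} bounded the number of sections of a non-isotrivial fibration in terms of $g$, $q$ and the number of singular fibres, and Heier \cite{H} made the bound effective. Bounds of another kind are exponential in the Mordell--Weil rank; see Buium \cite{Bu}, and \cite{DGH} for number fields. Uniform bounds for torsion points of abelian varieties over function fields are due to Looper and Yap \cite{L-Y}. In positive characteristic the number of sections is unbounded \cite{CUV}.

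Lang's conjectures, applied to fibre powers, imply uniformity (\cite{CHM}, \cite{A-Vo}). That argument uses noetherian induction and does not estimate the growth in $g$. Recently, the finiteness of the set of rational and elliptic curves on each surface of general type was deduced in \cite{EC} from an inequality announced by OpenAI. We know that inequality only through \cite{EC}, and we use neither result.

The closest work to ours is Miyaoka's. Bogomolov \cite{Bo1} proved that curves of given genus form a bounded family on a surface of general type with $K^2>c_2$. Miyaoka \cite{Mi2} made this effective by means of an orbifold inequality, which he also used to count lines and conics \cite{Mi3}. Earlier inequalities of this kind are in \cite{L-M} and \cite{L}. The hypothesis $K^2>c_2$ is too strong for our problem: over a base of genus $0$ or $1$, the ratio $K^2/c_2$ can be less than $1/2$ however large $g$ is.

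\subsection{The strategy}

Let $C$ be a reduced curve on a minimal surface of general type, for instance a union of sections. Simpson \cite{S} derived the Bogomolov--Miyaoka--Yau inequality from the stability of the Higgs bundle $\cO\oplus\Omega$. We take instead
$$E=\Sym^n(\cO\oplus\Omega),$$
and allow a small fractional pole along $C$ in one direction only, the $n$-th power of the conormal line. If the resulting Higgs bundle is semistable, its discriminant is non-negative. For $n=1$ this is Miyaoka's inequality. As $n$ grows, the range in which it bounds $K\cdot C$ widens from $c_2<K^2$ to $c_2<3K^2$. By Xiao's slope inequality, this range contains the fibred surfaces of genus $g\geq5$ that we need.

Two difficulties arise. First, the singularities of $C$ are arbitrary; we treat them by an explicit construction on a log resolution. Second, the modified bundle may be unstable. We show that in this case a definite fraction of $C$ is tangent to a web of controlled degree. For such curves we prove a quantitative form of Bogomolov's argument with foliations. Either way we get a bound which is {\it linear} in $K^2$. The Hodge index theorem then cancels $K^2$ and leaves a bound linear in $g$.

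\subsection{The result}

Let $P$ be a point of $X_\eta$ over an algebraic closure of $\CC(B)$, let $C_P\subset X$ be the corresponding irreducible curve, and let $m_P$ be its degree over $B$. The {\bf height} and the {\bf discriminant} of $P$ are
$$h(P)=\frac{\omega\cdot C_P}{m_P},\qquad \delta(P)=\frac{2g(C_P)-2}{m_P}.$$
Our results are Theorems \ref{points}, \ref{lowbase} and \ref{allbase}. For fibred surfaces of genus $g\geq5$ they say the following.

\begin{enumerate}
\item {\it There is an absolute constant $c$ such that, if $q\geq1$, all but at most $c\,g$ algebraic points satisfy $h(P)\leq 32\,\delta(P)$.}
\item {\it For every $q\geq 0$ there is a constant $c(q)$ such that a non-constant fibred surface has at most $c(q)\,g$ sections.}
\end{enumerate}

The constants are effectively computable. In terms of moduli, once $\nu$ exceeds an absolute multiple of $g$, every rational or elliptic curve in $\bM_{g,\nu}$ lies in the boundary (Corollary \ref{moduli}).

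The inequalities of Vojta \cite{V} and Yamanoi \cite{Y} have the smaller coefficients $2+\epsilon$ and $1+\epsilon$ in place of $32$. They also have an additive constant depending on the surface, and it is the absence of this constant in (1) that allows us to count. In genus $2$, $3$ and $4$ our proof needs a hypothesis on the slope (Remark \ref{small}).

\section{Preliminaries}

For a reduced curve $C$ with irreducible components $C_i$ we set
$$\gamma(C)=\sum_i\big(g(C_i)-1\big),\qquad \gamma^+(C)=\sum_i\max\{g(C_i)-1,0\}.$$

\subsection{Surfaces of general type}

Let $X$ be a minimal surface of general type. We write $K=K_X$ and $\kappa=K^2$, and we measure degrees and slopes on $X$ against $K$. We will use these facts.

\begin{enumerate}
\item[(S1)] The bundle $\Sym^j\Omega_X$ is semistable, of slope $j\kappa/2$. See \cite{Bo2}, \cite{E} for $j=1$, and \cite{GKP} for tensor products.
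\item[(S2)] One has $c_2(X)\leq 5\kappa+36$. The system $|5K|$ is free, and it embeds the complement of the curves of degree $0$ (\cite{BHPV}, Chapter VII).
\item[(S3)] If $\Sigma$ is a simple normal crossing divisor on a smooth projective surface $X'$ and a multiple of $K_{X'}+\Sigma$ is effective, then $(K_{X'}+\Sigma)^2\leq 3e(X'\setminus\Sigma)$. Here $e$ is the topological Euler number (\cite{Mi1}, \cite{L}).
\end{enumerate}

On any surface, if $N$ is nef with $N^2>0$, the Hodge index theorem gives $A^2\leq (A\cdot N)^2/N^2$ for all $A$. For $A$ and $A'$ nef it also gives
\begin{equation}\label{hodge}
A\cdot A'\leq 2(A\cdot N)(A'\cdot N)/N^2 ,
\end{equation}
by the Cauchy--Schwarz inequality in $N^\perp$.

\subsection{Fibred surfaces}\label{fibred}

Let $f:X\to B$ have genus $g\geq2$, and let $F$ be the class of a fibre. Set
$$\chi_f=\chi(\cO_X)-(g-1)(q-1),\qquad e_f=c_2(X)-4(g-1)(q-1).$$
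Then $K_X^2=\omega^2+8(g-1)(q-1)$ and $12\chi_f=\omega^2+e_f$. The divisor $\omega$ is nef, by Arakelov's theorem. One has $\chi_f\geq0$, with equality only if $f$ is {\bf locally trivial} (\cite{BHPV}, Chapter III). This means that $X=(B'\times F_0)/G$, where $B'\to B$ is an \'etale Galois cover whose group $G$ acts faithfully on the curve $F_0$.

Xiao's inequality \cite{X} states that $\omega^2\geq(4-4/g)\chi_f$. Thus $\omega^2=0$ forces $f$ to be locally trivial. For $g\geq5$ and $q\geq1$ it gives
\begin{equation}\label{slope}
e_f\leq \tfrac{11}{4}\,\omega^2,\qquad c_2(X)\leq\tfrac{11}{4}\,K_X^2 .
\end{equation}

\subsection{Higgs sheaves}

A {\bf Higgs sheaf} on a smooth projective surface $Y$ is a torsion-free sheaf $\cG$ with a linear map $\theta:\cG\to\cG\otimes\Omega_Y$ such that $\theta\wedge\theta=0$. Slope stability is tested on $\theta$-invariant subsheaves. We set
$$\disc(\cG)=\frac{c_1(\cG)^2}{\operatorname{rk}\cG}-2\ch_2(\cG).$$

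\begin{lemma}\label{simpson}
Let $H$ be a nef and big divisor on $Y$.
\begin{enumerate}
\item An $H$-semistable Higgs sheaf has $\disc\geq0$.
\item The symmetric powers of an $H$-stable Higgs bundle are $H$-semistable.
\end{enumerate}
\end{lemma}

\begin{proof}
For stable bundles and ample $H$, both statements follow from the existence of a Hermitian--Yang--Mills metric (\cite{S}, Theorem 1 and Propositions 3.3, 3.4). Let $A$ be ample. The $H$-degrees of subsheaves are integers and their $A$-degrees are bounded above. So an $H$-stable Higgs sheaf is $(H+\epsilon A)$-stable for small $\epsilon>0$. Letting $\epsilon\to0$ gives (2). Passing to the double dual, which does not increase $\disc$, gives (1) in the stable case.

A strictly semistable $\cG$ is an extension of semistable Higgs sheaves $\cG'$, $\cG''$ of the same slope and of smaller ranks $r'$, $r''$. Then
$$\disc(\cG)=\disc(\cG')+\disc(\cG'')-\frac{r'r''}{r'+r''}\Big(\frac{c_1(\cG')}{r'}-\frac{c_1(\cG'')}{r''}\Big)^2 ,$$
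and we conclude by induction and the Hodge index theorem.
\end{proof}

Let $X$ be minimal of general type. Give $\cO_X\oplus\Omega_X$ the Higgs field with $\theta(1)=0$ and $\theta(\xi)=1\otimes\xi$ for $\xi\in\Omega_X$. For $n\geq1$ put
$$E=\Sym^n(\cO_X\oplus\Omega_X)=\bigoplus_{j=0}^n\Sym^j\Omega_X,\qquad R=\operatorname{rk}E=\binom{n+2}{2}.$$
The induced field is differentiation: $\theta(\xi^j)=j\,\xi^{j-1}\otimes\xi$. In particular, an invariant subsheaf containing $\Sym^n\Omega_X$ is all of $E$.

\begin{lemma}\label{E}
The Higgs bundle $E$ is semistable, and
$$c_1(E)=\frac{Rn}{3}K,\qquad \disc(E)=\frac{Rn(n+3)}{18}\,(3c_2-\kappa).$$
\end{lemma}

\begin{proof}
The proper non-zero saturated invariant subsheaves of $\cO_X\oplus\Omega_X$ are $\cO_X$ and the sheaves $\cO_X\oplus\cN$ with $\cN\subset\Omega_X$ of rank one. By (S1) they have slope at most $\kappa/4<\kappa/3$, so Lemma \ref{simpson} applies. We have $\disc(\cO_X\oplus\Omega_X)=\frac23(3c_2-\kappa)$. By the splitting principle, $\Sym^n$ multiplies the first Chern class of a rank $3$ bundle by $Rn/3$, and its discriminant by $\binom{n+3}{4}=Rn(n+3)/12$.
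\end{proof}

\section{The conormal line of a singular curve}\label{conormal}

In this section $C$ is a reduced curve on a smooth projective surface $X$. We write $d=K_X\cdot C$ and $\gamma=\gamma(C)$.

\subsection{The divisor $D$}

Let $\pi:X'\to X$ be the minimal sequence of blow-ups for which the strict transform $C'$ is smooth and $\Sigma=\pi^{-1}(C)_{red}$ has simple normal crossings. For each centre $x$, let $e_x$ be the total transform on $X'$ of its exceptional curve, and let $m_x\geq1$ be the multiplicity at $x$ of the strict transform of $C$.

The centres are of three kinds: the points $p\in\Sing C$; the {\bf free} centres, which lie on one earlier exceptional curve; and the {\bf satellite} centres, which lie on two. Let $r_p$ be the number of branches of $C$ at $p$, and let $E_p\subset X'$ be the strict transform of the first exceptional curve over $p$. Set
$$Z=\sum_{p\in\Sing C}e_p,\qquad D=C'+\sum_{x\text{ free}}e_x .$$
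The support of $D$ consists of all components of $\Sigma$ except the $E_p$. The maximal ideal of $p$ generates $\cO(-e_p)$. Every component of $e_p$ has multiplicity at most $m_p$: when it is created it meets the strict transform of $C$, whose intersection number with $e_p$ is $m_p$.

\begin{lemma}\label{D}
We have $D=K_{X'/X}+\Sigma-2Z$ and $D\cdot e_p=m_p$. Moreover
$$D^2\geq 2\gamma-d-\sum_{p}(2m_p-r_p).$$
At each point of $D\cap E_p$ the local intersection number is $1$.
\end{lemma}

\begin{proof}
The $e_x$ are orthogonal, of square $-1$. We have $K_{X'/X}=\sum e_x$ and $C'=\pi^*C-\sum m_xe_x$, and the reduced exceptional divisor is $Z-\sum_{x\text{ sat.}}e_x$. This gives the first two formulas. Intersecting the reduced exceptional divisor with $C'$, we see that the $m_x$ of the satellite centres over $p$ add up to $m_p-r_p$. By adjunction ${C'}^2=2\gamma-d-\sum m_x$. Hence
$$D^2={C'}^2+\sum_{x\text{ free}}(2m_x-1)=2\gamma-d-\sum_p(2m_p-r_p)+\sum_{x\text{ free}}(m_x-1).$$
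Finally, if $E_p$ meets the rest of $\Sigma$ in $k$ points, then $D\cdot E_p=(k-2)-2Z\cdot E_p=k$.
\end{proof}

\subsection{The line bundle $\Lambda$}

Pull-back of forms defines a map
$$j:\pi^*\Omega_X\longrightarrow\Omega_{X'}(\log\Sigma)(-Z).$$
Indeed, let $x_1,x_2$ be coordinates at $p$, and write locally $x_i=zy_i$ with $z$ an equation of $Z$. Then
\begin{equation}\label{dx}
dx_i=z\,(y_i\,d\log z+dy_i).
\end{equation}
At each point of $Z$ one of the $y_i$ is a unit, and $d\log z$ has a non-zero residue. So $j$ vanishes at no point of $Z$, and clearly at no other point. By Lemma \ref{D}, the divisor of $\det j$ is $D$. It follows that the kernel of $j|_D$ is a line subbundle
$$\Lambda\subset\pi^*\Omega_X|_D$$
on the (possibly non-reduced) curve $D$. We call it the {\bf conormal line}.

\begin{lemma}\label{Lambda}
\begin{enumerate}
\item On each reduced exceptional component of $D$ over $p$, the bundle $\Lambda$ is a constant line in the cotangent space $T_p^*X$. On $D\cap\pi^{-1}(p)$ it takes at most $r_p$ values.
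\item $\deg_D\Lambda\geq d-2\gamma$.
\item Near a point of $D\cap\pi^{-1}(p)$, the bundle $\Lambda$ is generated by a section $\xi$ of $\pi^*\Omega_X$ whose restriction to the reduced exceptional divisor is a constant covector.
\end{enumerate}
\end{lemma}

\begin{proof}
An exceptional component of $D$ maps to a point of the first blow-up. So we may choose the coordinates in such a way that $y_2$ vanishes on it. Then $dy_2$ vanishes on it as a logarithmic form, and by \eqref{dx} so does $j(dx_2)$. Thus $\Lambda$ is spanned there by $dx_2$. Every connected component of $D\cap\pi^{-1}(p)$ meets $C'$, because each $e_x$ has connected support and meets $C'$. This proves (1).

On $C'$, the bundle $\Lambda$ is the kernel of $\pi^*\Omega_X|_{C'}\to\Omega_{C'}$, so it has degree at least $d-2\gamma$. The other components of $D$ contribute $0$ by (1). This proves (2).

For (3), choose coordinates so that $\Lambda$ is generated by $dx_2+\phi\,dx_1$, with $\phi$ vanishing at the given point. By (1), $\phi$ vanishes on the exceptional components of $D$. If $E_p$ passes through the point, an equation of $D$ restricts to a local parameter on $E_p$, by Lemma \ref{D}. Subtracting a multiple of this equation from $\phi$, we make $\phi$ vanish on $E_p$ as well.
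\end{proof}

\section{The special case: curves tangent to a web}

From now until the end of section \ref{canonical}, $X$ is a minimal surface of general type.

\subsection{Curves with few singular points}

The following is a version for reducible curves of an inequality of Lu and Miyaoka \cite{L-M}.

\begin{lemma}\label{few}
Every reduced curve $C\subset X$ satisfies
$$K\cdot C\leq 4\gamma(C)+3c_2-\kappa+\#\Sing C.$$
\end{lemma}

\begin{proof}
We have $K_{X'}+\Sigma=\pi^*K+D+2Z$. Since $m_p\geq r_p$, Lemma \ref{D} gives
$$(K_{X'}+\Sigma)^2=\kappa+2d+D^2+\sum_p(4m_p-4)\geq\kappa+d+2\gamma+\sum_p(3r_p-4).$$
On the other hand $e(X'\setminus\Sigma)=c_2+2\gamma+\sum_p(r_p-1)$. Now apply (S3).
\end{proof}

\subsection{Webs}

\begin{definition}
A {\bf web of order $w\geq0$} is a non-zero section $\sigma$ of $\Sym^w\Omega_X\otimes\cO(M)$, for a divisor $M$. Its {\bf degree} is $M\cdot K$. A reduced curve is {\bf tangent} to $\sigma$ if $\sigma$ pulls back to the zero differential on its normalization.
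\end{definition}

We allow $\sigma$ to vanish along a divisor. The components of that divisor then count as tangent to $\sigma$.

\begin{proposition}\label{web}
Given $w_0$ and $y$, there is a constant $b_0=b_0(w_0,y)$, independent of $X$, with the following property. If $C$ is tangent to a web of order at most $w_0$ and degree at most $y\kappa$, then
$$K\cdot C\leq4\gamma^+(C)+b_0\kappa .$$
\end{proposition}

\begin{proof}
We write $u\ll\kappa$ if $u$ is bounded above by $\kappa$ times a constant depending only on $w_0$ and $y$. We may discard from $C$ any set of components of total degree $\ll\kappa$. In particular we discard those of degree $0$.

{\bf Step 1: passing to a cover.} Let $\PP\to X$ be the bundle of tangent directions, and $L$ the tautological divisor, so that $\cO(L)$ has direct image $\Omega_X$. Omitting pull-backs, we have $K_\PP=-2L+2K$ and $L^2\cdot K=\kappa$.

The web defines a divisor on $\PP$. It is the sum of the pull-back of an effective divisor $V$ and of at most $w_0$ irreducible surfaces dominating $X$, with classes $w_iL+M_i$. Here $M=V+\sum M_i$, and $M_i\cdot K\geq-w_i\kappa/2$ by (S1). Hence $V\cdot K\ll\kappa$ and $|M_i\cdot K|\ll\kappa$. Discard the components of $C$ contained in $V$. The tangent lift of each remaining component lies in one of these surfaces, and we may treat the surfaces separately. So assume that all the lifts lie in one surface $W$, of class $w_1L+M_1$.

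Choose three general sections $s_0,s_1,s_2$ of $5K$. By (S2) they define a morphism $X\to\PP^2$ which is \'etale at the generic points of $C$. The forms
$$a_0=s_1ds_2-s_2ds_1,\quad a_1=s_2ds_0-s_0ds_2,\quad a_2=s_0ds_1-s_1ds_0$$
are sections of $L+10K$ on $\PP$, and have no common zero over the \'etale locus. Take a resolution $S\to W$ on which their moving parts $\bar a_i$ generate a line bundle $\cO(A)$. Let $N$ be the pull-back of $K$ to $S$. Then $A$ and $N$ are nef, and
$$N^2=w_1\kappa,\qquad A\cdot N\leq(L+10K)\cdot W\cdot K\ll\kappa .$$

Write $K_S=N+\Ram$, where $\Ram$ is the ramification divisor of $S\to X$. By adjunction, $K_S\cdot N$ plus the $K$-degree of the conductor on the normalization of $W$ equals
$$(K_\PP+W)\cdot W\cdot K=w_1^2\kappa+2(w_1-1)M_1\cdot K\ll\kappa .$$
So we may discard the components whose lift lies in $\Sing W$, and then those whose strict transform on $S$ lies in $\Ram$. Each remaining component $C_i$ is the birational image of a curve $\Gamma_i\subset S$ not contained in $\Ram$.

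{\bf Step 2: the minimal model.} The surface $S$ is of general type. Let $\beta:S\to S_0$ be its minimal model, and write $K_S=Q+\Exc$ with $Q=\beta^*K_{S_0}$. Since $|5N|$ is free and $5\,\Exc$ is fixed in $|5K_S|$, we have $\Exc\leq\Ram$. Thus $Q-N$ is effective and supported on $\Ram$. So no $\Gamma_i$ is contracted by $\beta$, and the curve $\Gamma=\bigcup\beta(\Gamma_i)$ satisfies
\begin{equation}\label{compare}
K\cdot C\leq K_{S_0}\cdot\Gamma,\qquad \gamma(\Gamma)=\gamma(C).
\end{equation}
Moreover $Q\cdot N\leq K_S\cdot N\ll\kappa$. By the Hodge index theorem and (S2),
$$\kappa\leq N^2\leq Q^2\ll\kappa,\qquad c_2(S_0)\ll\kappa .$$

{\bf Step 3: the foliation.} Since $\sum\bar a_is_i=0$, the expression $\sum\bar a_i\,ds_i$ is a well defined section of $\Omega_S(A+5N)$. Consider a point of $S$ at which $S\to\PP^2$ is \'etale, and let $v$ be the tangent direction of $X$ that it represents. At this point the form is a non-zero multiple of $\det(s,ds(v),ds(\,\cdot\,))$, so its kernel is the direction lying over $v$. The form therefore defines a foliation for which every $\Gamma_i$ is invariant.

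Let $\cN\subset\Omega_{S_0}$ be the saturated conormal line bundle of this foliation on $S_0$. By \eqref{hodge},
$$-\cN\cdot K_{S_0}\leq(A+5N)\cdot Q\ll\kappa ,$$
while $\cN\cdot K_{S_0}\leq Q^2/2$ by (S1). The Hodge index theorem now gives $\cN^2\ll\kappa$. So the number of singular points of the foliation is at most
$$c_2(\Omega_{S_0}\otimes\cN^{-1})=c_2(S_0)-\cN\cdot K_{S_0}+\cN^2\ll\kappa .$$
The invariant curve $\Gamma$ is smooth away from these points. We conclude by Lemma \ref{few}, applied on $S_0$, and \eqref{compare}.
\end{proof}

\section{The modified Higgs bundle}

Let $C\subset X$ be a reduced curve with $d=K\cdot C>0$, and keep the notation of section \ref{conormal}. Fix $n\geq1$ and a rational number $\alpha$ with
$$0<\alpha\leq\frac1{2n+2}.$$

\subsection{The construction}

To each $p\in\Sing C$ we attach a subspace $U_p\subset\Sym^nT_p^*X$, of dimension $u_p$, and a weight $t_p$.
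\begin{enumerate}
\item If $m_p\leq2n+1$, we call $p$ {\bf small}. We let $U_p$ be the span of the $n$-th powers of the values of $\Lambda$ on $D\cap\pi^{-1}(p)$, and put $t_p=1$.
\item If $m_p\geq2n+2$, we call $p$ {\bf large}. We let $U_p$ be the whole space, and put $t_p=2$.
\end{enumerate}
In the first case $u_p\leq r_p$ by Lemma \ref{Lambda}, and in the second $u_p=n+1$. So in both cases
\begin{equation}\label{gain}
2t_pm_p-u_pt_p^2\geq2m_p-r_p .
\end{equation}

By Kawamata's covering theorem (\cite{KMM}, Theorem 1-1-1), there is a finite Galois cover $\rho:Y\to X'$, with $Y$ smooth, such that $\rho^*\Sigma$ is divisible by the denominator of $\alpha$. Put $\psi=\pi\circ\rho$ and $\cE=\psi^*E$, with the pulled back Higgs field. We have effective integral divisors
$$D_\alpha=\alpha\rho^*D,\qquad Z_\alpha=\sum_pZ_{\alpha,p},\qquad Z_{\alpha,p}=\alpha t_p\,\rho^*e_p .$$
Let $\tau$ and $\zeta$ be local equations of $D_\alpha$ and $Z_\alpha$. All intersection numbers on $Y$ will be divided by $\deg\rho$.

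We enlarge $\cE$ in two steps. First, extend a basis of $U_p$ to sections $v_1,\dots,v_{u_p}$ of $\Sym^n\Omega_X$ near $p$. Let $\cG_1$ be generated by $\cE$ and the $v_i/\zeta$. This does not depend on the extension, because $\zeta$ divides the pull-back of every function vanishing at $p$. The sheaf $\cG_1$ is locally free, and
\begin{equation}\label{quot1}
\cG_1/\cE\simeq\bigoplus_pU_p\otimes\cO_{Z_{\alpha,p}}(Z_{\alpha,p}).
\end{equation}

Second, near each point of $D$ take a section $\xi$ of $\pi^*\Omega_X$ generating $\Lambda$. Over $\Sing C$ we choose it as in Lemma \ref{Lambda} (3). Let $\cG$ be generated by $\cG_1$ and $\xi^n/\zeta\tau$. Away from $D_\alpha$ we set $\cG=\cG_1$.

\begin{lemma}\label{G}
The sheaf $\cG$ is well defined, locally free and Galois-invariant. The Higgs field of $\cE$ extends to $\cG$, and
\begin{equation}\label{quot2}
\cG/\cG_1\simeq\rho^*\Lambda^{n}|_{D_\alpha}\otimes\cO_Y(D_\alpha+Z_\alpha).
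\end{equation}
\end{lemma}

\begin{proof}
We first check that $\xi^n/\zeta$ is part of a local basis of $\cG_1$. This is clear except over a small point $p$. There the multiplicities of $\alpha e_p$ are less than $1$. So, by Lemma \ref{Lambda} (3), $\xi^n$ is congruent modulo $\zeta$ to a non-zero element of $U_p$, as required. Hence each local choice of $\xi$ defines a locally free sheaf.

Let $\xi'$ be another choice. Then $\xi'\equiv u\xi$ modulo the ideal of $D$, for a unit $u$. We claim that
$$({\xi'}^n-u^n\xi^n)/\zeta\tau\in\cG_1 .$$
It is enough to check this along each prime divisor of $Y$. Along one which is not in $D_\alpha$, both terms lie in $\cG_1$. Consider one lying over a component of multiplicity $k\geq1$ in $D$. The numerator vanishes to order at least $k$ on that component, so it is divisible by $\tau$. This suffices for the components of $C'$ and for those over large points. Over a small point, the component has multiplicity at most $\alpha(k+2n+1)\leq k$ in $\alpha(D+e_p)$, so the numerator is divisible by $\zeta\tau$. The claim follows. It shows that $\cG$ is well defined, and it gives \eqref{quot2}. Galois invariance is clear from the construction.

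For the Higgs field, recall that $\pi^*\Omega_X$ maps into $\Omega_{X'}(\log\Sigma)(-Z)$ and that $\xi$ maps into $\Omega_{X'}(\log\Sigma)(-Z-D)$. Therefore
\begin{align*}
\theta(v_i/\zeta)&\in\cE\otimes\rho^*\Omega_{X'}(\log\Sigma)\big(Z_\alpha-\rho^*Z\big),\\
\theta(\xi^n/\zeta\tau)=n\,\xi^{n-1}\otimes\xi/\zeta\tau&\in\cE\otimes\rho^*\Omega_{X'}(\log\Sigma)\big(Z_\alpha+D_\alpha-\rho^*(Z+D)\big).
\end{align*}
The pull-back of a logarithmic form has at most simple poles. Since $2\alpha<1$, each twist imposes a zero along every divisor where the left hand side could have a pole. Hence $\theta(\cG)\subset\cE\otimes\Omega_Y$.
\end{proof}

\subsection{The discriminant}

\begin{lemma}\label{disc}
We have $c_1(\cG)\cdot\psi^*K=Rn\kappa/3+\alpha d$, and
$$\disc(\cG)\leq\disc(E)-\frac43\,\alpha n\,(d-3\gamma)+\alpha^2\Big(\frac{C^2}{R}+d-2\gamma\Big).$$
\end{lemma}

\begin{proof}
If $\cN$ is a line bundle on an effective divisor $T$, then $\cN(T)$ has $\ch_1=T$ and $\ch_2=\deg_T\cN+T^2/2$. So by \eqref{quot1} and \eqref{quot2}, $c_1(\cG)$ is the pull-back of
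$$\pi^*c_1(E)+\alpha T,\qquad T=D+\sum u_pt_pe_p .$$
The divisor $T-\pi^*C$ is exceptional, so $T\cdot\pi^*K=d$ and $T^2\leq C^2$. This gives the first formula, and also
$$\frac{c_1(\cG)^2-c_1(E)^2}{R}\leq\frac23\,\alpha nd+\alpha^2\frac{C^2}{R}.$$
In the same way,
\begin{align*}
2\ch_2(\cG)-2\ch_2(E)&=2\alpha n\deg_D\Lambda+\alpha^2\Big(D^2+\sum_p(2t_pm_p-u_pt_p^2)\Big)\\
&\geq2\alpha n(d-2\gamma)-\alpha^2(d-2\gamma),
\end{align*}
by Lemma \ref{Lambda} (2), Lemma \ref{D} and \eqref{gain}. Subtract the second estimate from the first.
\end{proof}

\subsection{The unstable case}

\begin{proposition}\label{dichotomy}
At least one of the following holds.
\begin{enumerate}
\item One has the inequality
$$\frac43\,\alpha n\,(d-3\gamma)\leq\frac{Rn(n+3)}{18}(3c_2-\kappa)+\alpha^2\Big(\frac{C^2}{R}+d-2\gamma\Big).$$
\item Some union $C_*$ of components of $C$, with $K\cdot C_*\geq d/R$, is tangent to a web of order at most $R$ and degree at most $Rn\kappa/3+\alpha d$.
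\end{enumerate}
\end{proposition}

\begin{proof}
If $\cG$ is $\psi^*K$-semistable, then (1) follows from Lemmas \ref{simpson}, \ref{E} and \ref{disc}. Suppose it is not, and let $\cG'$ be its maximal destabilizing Higgs subsheaf, of rank $r<R$. Being unique, $\cG'$ is Galois-invariant. So it agrees generically with $\psi^*\cS$, for a saturated $\theta$-invariant subsheaf $\cS\subset E$.

Let $C_*$ be the union of those components of $C$ at whose general point the fibre of $\cS$ contains $\xi^n$, where $\xi$ is a conormal vector. Put $d_*=K\cdot C_*$ and $\mu=n\kappa/3$. We compare $\cG'$ with $\psi^*\cS$ in codimension one. Curves contracted by $\psi$ have degree $0$ and may be ignored. Elsewhere $\cG$ is obtained from $\cE$ by adjoining $\xi^n/\tau$. So $\cG'$ exceeds $\psi^*\cS$ only over $C_*$, and there the quotient embeds in a line bundle on $D_\alpha$. As $\cG'$ destabilizes $\cG$, we get
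$$\frac{\deg\cS+\alpha d_*}{r}>\mu+\frac{\alpha d}{R}.$$
In particular $\deg\cS>-\alpha d$. Since $\deg\cS\leq r\mu$ by Lemma \ref{E}, we also get $d_*>d/R$.

The annihilator $\cS^\perp\subset E^\vee=\bigoplus_{j\leq n}\Sym^jT_X$ has degree $\deg\cS-R\mu$. Let $\cI$ be its projection to $\Sym^nT_X$. This is not zero, for otherwise $\cS$ would contain $\Sym^n\Omega_X$ and so be all of $E$. By (S1), the kernel of $\cS^\perp\to\cI$ has degree at most $0$. Hence
$$\deg\cI\geq-R\mu-\alpha d .$$
Local sections of $\cI$ are binary forms of degree $n$ on the cotangent spaces, and along $C_*$ they all vanish at $\xi$.

Let $k$ be the rank of $\cI$, and put $w=k(n+1-k)\leq R$. The Wronskian of $k$ binary forms of degree $n$ is a covariant of degree $w$. It is non-zero if the forms are linearly independent, and it vanishes at any common root. So it gives a non-zero map
$$\det\cI\longrightarrow\Sym^wT_X\otimes\cO\Big(-\binom k2K\Big),$$
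whose values along $C_*$ vanish at $\xi$. (For $k=n+1$ this is the determinant, which vanishes on $C_*$.) The isomorphism $T_X\simeq\Omega_X(-K)$ takes the tangent line of a curve to its conormal line. It turns this map into a web of order $w$ to which $C_*$ is tangent, with
$$M=-c_1(\cI)-\Big(w+\binom k2\Big)K .$$
Since $M\cdot K\leq-\deg\cI$, we are in case (2).
\end{proof}

\begin{remark}
For $n=1$, inequality (1) reads
$$\frac{\alpha^2}{2}(C^2+3d-6\gamma)-2\alpha(d-3\gamma)+3c_2-\kappa\geq0,$$
which is the inequality of \cite{Mi2}. In general, the product of the constant term and the coefficient of $C^2$, divided by the square of the linear term, is proportional to $1+3/n$. Large $n$ thus gains a factor close to $4$.
\end{remark}

\section{The uniformity theorems}

\subsection{The canonical degree}\label{canonical}

\begin{proposition}\label{degree}
There is an absolute constant $b$ such that, if $c_2(X)\leq\frac{11}{4}\kappa$, every reduced curve $C\subset X$ satisfies
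$$K\cdot C\leq63\,\gamma^+(C)+b\kappa .$$
\end{proposition}

\begin{proof}
We may delete the components with $K\cdot C_i\leq63\,\gamma^+(C_i)$. So assume that there are none and that $C\neq0$. We show that $d/\kappa$ is bounded by an absolute constant.

Put $a=20/21$. Since $a^2>29/32$, we can fix $n$ once and for all so that
$$\epsilon:=a^2-\frac{29}{32}\Big(1+\frac3n\Big)>0 .$$
Set $\alpha=\frac23\,aRn\kappa/d$. If $\alpha>1/(2n+2)$, then $d/\kappa$ is bounded. Otherwise Proposition \ref{dichotomy} applies.

In case (2), the web has degree at most $Rn\kappa$. Proposition \ref{web} gives
$$K\cdot C_*\leq\tfrac4{63}\,K\cdot C_*+b_0(R,Rn)\,\kappa .$$
As $d\leq R\,K\cdot C_*$, this bounds $d/\kappa$.

In case (1), collect the terms in $\gamma$ on the right hand side. Their coefficient $4\alpha n-2\alpha^2$ lies between $0$ and $4\alpha n$, and $\gamma\leq d/63$. Also $C^2\leq d^2/\kappa$ and $3c_2-\kappa\leq\frac{29}{4}\kappa$. Hence
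$$\frac43\,\alpha n\,a\,d\leq\frac{29}{72}\,Rn(n+3)\kappa+\frac{\alpha^2d^2}{R\kappa}\Big(1+\frac{R\kappa}{d}\Big).$$
Substituting the value of $\alpha$ and dividing by $\frac49Rn^2\kappa$, we find
$$2a^2\leq\frac{29}{32}\Big(1+\frac3n\Big)+a^2\Big(1+\frac{R\kappa}{d}\Big).$$
Therefore $d/\kappa\leq R/\epsilon$.
\end{proof}

\subsection{Algebraic points}

\begin{theorem}\label{points}
There is an absolute constant $c$ with the following property. If $f:X\to B$ is a fibred surface of genus $g\geq5$ and $q\geq1$, then at most $c\,g$ points $P\in X_\eta(\overline{\CC(B)})$ satisfy
$$h(P)>32\,\delta(P).$$
\end{theorem}

\begin{proof}
Suppose first that $f$ is locally trivial. After an \'etale base change $X=B'\times F_0$. The Riemann--Hurwitz formula for the projection to $F_0$ then gives $h(P)\leq\delta(P)$ for all $P$. Since $\delta(P)\geq0$, there is nothing to count.

Otherwise $\omega^2>0$, and $K\equiv\omega+(2q-2)F$ is nef and big. By \eqref{slope}, Proposition \ref{degree} applies to $X$. Take a finite Galois-invariant set of $m$ points with $h(P)>32\,\delta(P)$, and let $C$ be the union of the curves $C_P$. Then $C\cdot F=m$. Each $C_P$ has genus at least $1$, and
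$$63\big(g(C_P)-1\big)=\tfrac{63}{2}\,m_P\,\delta(P)\leq\tfrac{63}{64}\,\omega\cdot C_P\leq\tfrac{63}{64}\,K\cdot C_P .$$
Hence $d=K\cdot C\leq64\,b\kappa$.

By adjunction $C_P^2\geq-K\cdot C_P$, so $C^2\geq-d$. Put $x=m/(g-1)$. The class $C-\frac x2K$ is orthogonal to $F$, so its square is not positive. Thus
$$\frac{x^2}{4}\,\kappa\leq xd-C^2\leq(x+1)\,d\leq64\,b\,(x+1)\,\kappa .$$
Cancelling $\kappa$, we obtain $x\leq256\,b+1$.
\end{proof}

\subsection{The rational and elliptic base cases}

A section $s$ has discriminant $2q-2$, and its height $h(s)=\omega\cdot s=-s^2$ is a non-negative integer.

\begin{lemma}\label{zero}
A non-constant fibred surface of genus $g\geq2$ has at most $2g+2$ sections of height $0$.
\end{lemma}

\begin{proof}
If $\omega^2>0$, such a section would be numerically trivial by the Hodge index theorem, which is absurd. If $\omega^2=0$, then $X=(B'\times F_0)/G$ with $G\neq1$. The sections of height $0$ correspond to the points of $F_0$ fixed by $G$, and a non-trivial automorphism of $F_0$ has at most $2g+2$ fixed points.
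\end{proof}

\begin{theorem}\label{lowbase}
A non-constant fibred surface of genus $g\geq5$ over a rational or elliptic curve has at most $(c+3)\,g$ sections.
\end{theorem}

\begin{proof}
For $q=1$ every section has discriminant $0$. We apply Theorem \ref{points} to the sections of positive height and Lemma \ref{zero} to the others.

For $q=0$, make a double base change branched at four points whose fibres are smooth. The result is a fibred surface over an elliptic curve, with at least as many sections. If it were constant, $f$ would be smooth and isotrivial over $\PP^1$, and hence constant.
\end{proof}

\begin{corollary}\label{moduli}
If $g\geq5$ and $\nu>(c+3)\,g$, every rational or elliptic curve in $\bM_{g,\nu}$ is contained in the boundary.
\end{corollary}

\begin{proof}
Since $\nu>2g+2$, the interior is a fine moduli space. A curve of genus at most $1$ meeting it gives a fibred surface with $\nu$ distinct sections, which must be a product $B\times F_0$. Every map $B\to F_0$ is constant, so the map to moduli is constant, a contradiction.
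\end{proof}

\subsection{Bases of higher genus}

\begin{theorem}\label{allbase}
For every $q\geq0$ there is a constant $c(q)$ such that a non-constant fibred surface of genus $g\geq5$ over a curve of genus $q$ has at most $c(q)\,g$ sections.
\end{theorem}

\begin{proof}
We may assume $q\geq2$. By Theorem \ref{points} and Lemma \ref{zero}, it remains to bound the number of sections of a given height $h$, with $1\leq h\leq64(q-1)$. Take $m\geq g-1$ distinct sections of this height, and let $C$ be their sum.

We first bound the Picard number $\varrho$ of $X$. Put $x=m/(g-1)\geq1$. From $(C-\frac x2\omega)^2\leq0$ and $C^2\geq-mh$ we get $x^2\omega^2/4\leq mh(x+1)$, so $\omega^2\leq8h(g-1)$. By \eqref{slope},
$$c_2(X)\leq(22h+4q-4)(g-1).$$
The irregularity of $X$ is at most $g+q$, so
$$\varrho\leq b_2(X)\leq c_2(X)+4(g+q)\leq c'qg$$
for an absolute constant $c'$.

The negative of the intersection form makes $F^\perp/\RR F$ a euclidean space, of dimension $\varrho-2$. A section $s$ gives a vector $v_s=s-\omega/(2g-2)$ in it. For distinct sections $s,t$ of our set,
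$$\langle v_s,v_s\rangle=h+\lambda,\qquad\langle v_s,v_t\rangle=\lambda-s\cdot t,$$
where
$$\lambda=\frac h{g-1}-\frac{\omega^2}{4(g-1)^2}\leq\frac h{g-1}.$$

{\bf Case (1): $g-1<8h^2$.} The $v_s$ lie in the ball of radius $\sqrt{2h}$, and their mutual distances are at least $\sqrt{2h}$. So $m\leq3^\varrho$, which in this case is bounded in terms of $q$.

{\bf Case (2): $g-1\geq8h^2$.} Here $\lambda\leq1/(8h)$. Suppose that $s$ meets exactly $k$ of the other sections, and let $u$ be the sum of their vectors. Then
$$\langle u,v_s\rangle\leq-\frac{7k}8,\qquad\langle u,u\rangle\leq kh+\frac{k^2}{8h},\qquad\langle v_s,v_s\rangle\leq\frac{9h}8 .$$
The Cauchy--Schwarz inequality gives $49k^2\leq72kh^2+9k^2$, so $k\leq2h^2$. We can therefore select $m'\geq m/(2h^2+1)$ pairwise disjoint sections. Their Gram matrix is $h$ times the identity plus a matrix of rank at most one, so $m'-1\leq\varrho-2$. Hence $m\leq(2h^2+1)\,c'qg$.

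Summing over $h$ finishes the proof.
\end{proof}

\begin{remark}\label{small}
The hypothesis $g\geq5$ was used only to obtain \eqref{slope}. So Theorems \ref{points}, \ref{lowbase} and \ref{allbase} also hold in genus $2$, $3$ and $4$ for the surfaces with $\omega^2\geq\frac{16}5\chi_f$. The method requires $c_2<3K^2$, and Xiao's inequality does not guarantee this for $g\leq4$.
\end{remark}

\end{document}
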